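\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jet}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}

\title{Self-similarity of type I singularity models\\ of the mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{step}{Step}
\newtheorem{case}{Case}

\begin{document}

\maketitle

\begin{abstract}
We consider the limits obtained by rescaling a closed mean curvature flow in $\R^{n+1}$ around points of large curvature at a type I singularity. If the center of rescaling is fixed, the limit shrinks homothetically, by a theorem of Huisken. It is a well known problem whether blow-up limits with moving centers are self-similar as well. We settle this problem for type I singularities of embedded hypersurfaces. For $n=2$ every singularity model is a shrinker. For every $n\ge3$ we construct a flow with an isolated type I singularity and a singularity model no two time slices of which are similar. We also construct immersed mean convex tori in $\R^3$ with a type I singularity at which no blow-up around points of maximal curvature is self-similar.
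\end{abstract}

\section{Introduction}

Let $M$ be a closed connected $n$-dimensional manifold and let $F(\cdot,t):M\to\R^{n+1}$ be a family of immersions solving
\begin{equation}\label{eq-mcf}
\frac{\partial}{\partial t}F=-H\nu ,
\end{equation}
where $\nu$ is a unit normal and $H$ is the mean curvature. We write $M_t$ for the hypersurface at time $t$, $A$ for its second fundamental form and $T$ for the first singular time. One always has $\max_{M_t}|A|^2\ge\frac1{2(T-t)}$. The flow is of \emph{type I} if
\begin{equation}\label{eq-typeI}
\max_{M_t}|A|^2\le\frac{C}{T-t}.
\end{equation}
Following Hamilton \cite{hamilton}, take points $p_i\in M$ and times $t_i\to T$ such that, for some fixed $\theta\in(0,1]$,
\begin{equation}\label{eq-theta}
Q_i:=|A|(p_i,t_i)\ge\theta\max_{M_{t_i}}|A| .
\end{equation}
Put $x_i=F(p_i,t_i)$ and rescale,
$$F_i(p,t)=Q_i\big(F(p,t_i+Q_i^{-2}t)-x_i\big).$$
If (\ref{eq-typeI}) holds, a subsequence of these flows, pointed at $p_i$, converges smoothly to a complete, connected, nonflat ancient solution. We call such a limit a \emph{singularity model}. The basic result about these limits comes from the monotonicity formula.

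\begin{theorem}[Huisken \cite{huisken}]\label{thm-huisken}
If the flow is of type I and $|x_i-x_0|\le C\sqrt{T-t_i}$ for a fixed point $x_0$, then the singularity model shrinks homothetically.
\end{theorem}

The points $x_i$ may approach their limit much more slowly than this, and then the monotonicity formula does not identify the model. B.~Choi, Haslhofer and Hershkovits \cite{note} single out the question whether all blow-up limits are self-similar as a fundamental open problem for the mean curvature flow. For embedded mean convex surfaces a positive answer was conjectured by Ilmanen and by White (see \cite{note,white}), and it is shown in \cite{note} that this conjecture is equivalent to the finiteness of the number of spherical singularities. For type I singularities of embedded mean convex hypersurfaces the answer is positive in every dimension. Indeed, the models are convex by White \cite{white}, and convex ancient solutions of type I are shrinking spheres or cylinders by Lynch \cite{lynch}. Without convexity there are many ancient solutions of type I that are not self-similar, namely those coming out of unstable closed shrinkers (compare \cite{choi-mantoulidis}). The question is whether a singularity can produce such a solution.

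We show that it can. Call two immersed hypersurfaces \emph{similar} if they differ by a reparametrization, a Euclidean isometry and a dilation. All time slices of a static, shrinking, expanding, translating or rotating solution are similar to each other.

\begin{theorem}\label{thm-embedded}
Let $n\ge3$ and $0<\theta<1$. There is a type I mean curvature flow of closed embedded hypersurfaces in $\R^{n+1}$, with exactly one singular point, and a sequence satisfying (\ref{eq-theta}), whose singularity model has the form $N_t\times\R$ with $N_t\subset\R^n$ closed and embedded. No two time slices of this model are similar.
\end{theorem}

The restriction on the dimension is necessary.

\begin{theorem}\label{thm-surfaces}
Every singularity model of a type I mean curvature flow of closed embedded surfaces in $\R^3$ shrinks homothetically.
\end{theorem}

If self-intersections are allowed, then self-similarity fails already for mean convex surfaces, and it fails even if one rescales exactly at the maximum of the curvature.

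\begin{theorem}\label{thm-immersed}
There is a type I mean curvature flow of immersed tori in $\R^3$ with $H>0$ such that every singularity model obtained with $\theta=1$ has the form $N_t\times\R$, with $N_t$ a closed plane curve, and has no two similar time slices.
\end{theorem}

Thus embeddedness cannot be removed from the conjecture of Ilmanen and White. We do not know whether $\theta=1$ is possible in Theorem \ref{thm-embedded}.

The examples are thin tubes around a circle. Their cross sections are close, up to scale, to a closed shrinker $\Sigma\subset\R^n$. The cross section at distance $z$ from the singular point has size $\sqrt{z^m+T-t}$, and we push it off $\Sigma$ along an unstable eigenfunction with eigenvalue $\mu$. If the amplitude of the push is $\eps z^{m\mu}$, then by time $T$ every cross section with $z\ne0$ has moved the same small distance along one and the same ancient solution $N_t$. None of them has become singular, and all of them have changed shape. The amplitude must be smooth in $z$, so $\mu$ must be rational. On Angenent's torus \cite{angenent} a nontrivial eigenfunction with a rational eigenvalue was discovered by Berchenko-Kogan \cite{bk1,bk2}.

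To turn this picture into a solution we use Wa\.zewski's topological method. Angenent and Vel\'azquez \cite{av} used it to construct degenerate neckpinches, and it was used in \cite{lee-zhao,clsz} to construct closed flows with prescribed tangent flows. The use of a high polynomial weight to control the unstable modes follows the work of Bricmont and Kupiainen \cite{bricmont} on flat blow-up profiles for the semilinear heat equation.

The paper is arranged as follows. In section \ref{sec-linear} we find the eigenfunctions and derive the equation of a tube. In section \ref{sec-approx} we solve this equation approximately, and in section \ref{sec-exact} we correct the approximate solution to an exact one. Theorems \ref{thm-embedded} and \ref{thm-immersed} are proved in section \ref{sec-models}, and Theorem \ref{thm-surfaces} in section \ref{sec-surfaces}.

\section{Linearizing the flow of a thin tube}\label{sec-linear}

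Let $\Sigma$ be a closed, connected, two-sided immersed hypersurface in $\R^n$ that is a shrinker, $H=\frac12\langle p,\nu\rangle$. Here $p$ denotes both a point of $\Sigma$ and its position vector. For a small function $u$ on $\Sigma$ let $\Sigma_u$ be the graph parametrized by $P=p+u\nu$, with unit normal $\nu_u$ and mean curvature $H_u$. Put
$$\mathcal M(u)=\frac{\frac12\langle P,\nu_u\rangle-H_u}{\langle\nu,\nu_u\rangle}.$$
If $q=\mathrm{const}-t$, the hypersurfaces $\sqrt q\,\Sigma_{u(t)}$ move by mean curvature exactly when $qu_t=\mathcal M(u)$. Here and below we disregard tangential reparametrizations. We have $\mathcal M(0)=0$, and the linearization of $\mathcal M$ at $0$ is
$$L=\Delta-\tfrac12\langle p,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12 .$$
This operator is self-adjoint for the weight $e^{-|p|^2/4}$. We say that $\mu$ is an eigenvalue if $L\phi=\mu\phi$ for some $\phi\ne0$, so that the eigenvalues tend to $-\infty$. Translations in time and space give $LH=H$ and $L\langle e,\nu\rangle=\frac12\langle e,\nu\rangle$ for $e\in\R^n$ (see \cite{cm}). Let $\mu_1\ge1$ be the largest eigenvalue and $\phi_1$ its positive eigenfunction, normalized by $\min\phi_1=1$.

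\begin{definition}
An eigenfunction $\phi$ with eigenvalue $\mu$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $\mu$ is a positive rational number;
\item[(b)] none of $2\mu,3\mu,\dots$ is an eigenvalue;
\item[(c)] $\phi$ is neither a multiple of $H$ nor of the form $\langle e,\nu\rangle$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-eigen}
\emph{(i)} For every $n\ge3$ there is a closed embedded shrinker in $\R^n$ with an admissible eigenfunction.

\emph{(ii)} On the doubly covered circle $\sqrt2(\cos\vartheta,\sin\vartheta)$, $\vartheta\in\R/4\pi\mathbb Z$, the function $\cos(\vartheta/2)$ is admissible, with $\mu=7/8$.
\end{lemma}

\begin{proof}
In (ii) we have $L=\frac12\partial_\vartheta^2+1$, with eigenvalues $1-j^2/8$, $j\ge0$, and the assertion follows.

For (i) let $\Sigma$ be Angenent's embedded shrinker $S^1\times S^{n-2}$ \cite{angenent}. Its points are $p=(\varrho\omega,x_n)$, where $\omega\in S^{n-2}$ and $(\varrho,x_n)$ runs over a closed curve in the half plane $\varrho>0$. Let $k$ be the curvature of this curve, let a prime denote the derivative by arclength, and put
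$$\psi=\tfrac14|p|^2-(n-2)\log\varrho .$$
We check that $\omega_1e^\psi$ has eigenvalue $1$; this is the eigenfunction of \cite[Theorem 6.1]{bk1}. The shrinker equation says that $k=\langle D\psi,\nu\rangle$. Hence along the curve
$$\psi''=\frac12+(n-2)\frac{\varrho'^2}{\varrho^2}-k^2 .$$
For a function $v$ on the curve,
$$L(\omega_1v)=\omega_1\Big(v''-\psi'v'+\Big(k^2-(n-2)\frac{\varrho'^2}{\varrho^2}+\frac12\Big)v\Big).$$
If $v=e^\psi$ then $v''-\psi'v'=\psi''v$, and so $L(\omega_1e^\psi)=\omega_1e^\psi$.

Now let $\mu\ge1$ be the largest integer that is an eigenvalue of $L$. Then (a) and (b) hold. If $\mu\ge2$, every corresponding eigenfunction satisfies (c). If $\mu=1$, then $\omega_1e^\psi$ satisfies (c), since $H$ is rotationally invariant.
\end{proof}

Until the end of section \ref{sec-models} we fix $\Sigma$ and an admissible $\phi$ with eigenvalue $\mu$. We also fix an even integer $m\ge4$ such that $m\mu$ is an even integer, and set
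$$\gamma=\frac12-\frac1m .$$
Choose a smooth function $g$ with $g(x)=x^2$ for $|x|\le1$, $1\le g(x)\le2$ for $|x|\ge1$ and $g(x)=2$ for $|x|\ge2$. Let $\rho>0$ be small. For $z\in S^1=\R/2\pi\mathbb Z$, represented in $[-\pi,\pi]$, and for $t_0:=-\rho^m\le t<0$, define
$$r(z)=\rho\sqrt{g(z/\rho)},\qquad f=r^m,\qquad q=f(z)-t .$$
The singular time will be $T=0$. Note that $r=|z|$ for $|z|\le\rho$, and that $q$ is comparable to $\rho^m$ for $|z|\ge\rho$. Therefore, for every even $a\ge2$ and every $j\ge0$,
\begin{equation}\label{eq-r}
q^{j/2}|\partial_z^jr^a|\le C\min\big\{q^{a/m+j\gamma},\,(r^2-t)^{a/2}\big\},
\end{equation}
with $C$ independent of $\rho$. For the second bound we used $q\le r^2-t$.

Let $O_z=e^{z\Omega}$ be the rotation by the angle $z$ in the $(e_1,e_{n+1})$-plane, so that $\Omega e_1=e_{n+1}$. The map $\Psi(x,z)=O_z(x+e_1)-e_1$ embeds $\{x\in\R^n:|x|<1\}\times S^1$ in $\R^{n+1}$. Given a function $u(p,z,t)$, consider the tubes
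\begin{equation}\label{eq-tube}
X(p,z,t)=\Psi\big(\sqrt q\,(p+u\nu),\,z\big),\qquad (p,z)\in\Sigma\times S^1 .
\end{equation}
We write
$$\jet u=\big(u,\nabla u,\sqrt q\,u_z,\nabla^2u,\sqrt q\,\nabla u_z,qu_{zz}\big),\qquad
b=(b_1,b_2,b_3)=\Big(\sqrt q,\frac{f'}{\sqrt q},f''\Big),$$
where $\nabla$ acts on $\Sigma$. By (\ref{eq-r}), $|b|\le Cq^\gamma$.

\begin{lemma}\label{lem-equation}
There is a smooth function $\mathcal G(p,\xi,b)$, defined for small $\xi$ and $b$ and depending only on $\Sigma$, with the following properties. If $\jet u$ and $b$ are small, then $X(\cdot,\cdot,t)$ is an immersion, and it is an embedding if $\Sigma$ is embedded. It moves by mean curvature if and only if
\begin{equation}\label{eq-u}
qu_t=\mathcal G(p,\jet u,b).
\end{equation}
This equation is quasilinear,
\begin{equation}\label{eq-linearization}
\mathcal G(p,\jet u,0)=Lu+qu_{zz}+O(|\jet u|^2),
\end{equation}
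and $\mathcal G(p,\jet u,0)=\mathcal M(u)$ if the entries of $\jet u$ containing a $z$-derivative vanish. The quantities $\sqrt q\,H$ and $q|A|^2$ of the tube are smooth functions of $(p,\jet u,b)$, and at $(p,0,0)$ they equal $H$ and $|A|^2$ of $\Sigma$.
\end{lemma}

\begin{proof}
Put $P=p+u\nu$ and $Y=\sqrt q\,P=b_1P$. Then $Y_z=\frac12b_2P+\sqrt q\,u_z\nu$. Use indices $i,j$ for local coordinates on $\Sigma$. After applying $O_z^{-1}$, the derivatives of $X$ are
\begin{align*}
q^{-1/2}X_i&=P_i,\qquad X_z=e_{n+1}+Y_z+\Omega Y,\qquad \sqrt q\,X_t=-\tfrac12P+qu_t\nu,\\
q^{-1/2}X_{ij}&=P_{ij},\qquad X_{iz}=\sqrt q\,(u_z\nu)_i+\tfrac12b_2P_i+b_1\Omega P_i,\\
\sqrt q\,X_{zz}&=(qu_{zz}+b_2\sqrt q\,u_z)\nu+(\tfrac12b_3-\tfrac14b_2^2)P+b_1\big(2\Omega Y_z+\Omega^2(Y+e_1)\big).
\end{align*}
So, in the frame $q^{-1/2}\partial_i,\partial_z$, the metric, the rotated unit normal $\mathbf n$ and $\sqrt q\,A$ are smooth functions of $(p,\jet u,b)$. Only $\sqrt q\,A$ contains second derivatives of $u$, and it is affine in them. The normal component of (\ref{eq-mcf}) is (\ref{eq-u}) with
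$$\mathcal G=\frac{\frac12\langle P,\mathbf n\rangle-\sqrt q\,H}{\langle\nu,\mathbf n\rangle}.$$
For $b=0$ the spatial derivatives above are those of the graph $(p,y)\mapsto(p+u\nu,y)$ over $\Sigma\times\R$, with $\sqrt q\,\partial_z$ and $q\partial_z^2$ in place of $\partial_y$ and $\partial_y^2$. For this graph the first variations of the normal and of the mean curvature are $-\nabla u-u_ye_{n+1}$ and $-\Delta u-u_{yy}-|A|^2u$. This gives (\ref{eq-linearization}) and the remaining identities. Embeddedness follows from that of $\Psi$ and of the cross sections.
\end{proof}

\section{An approximate solution}\label{sec-approx}

The operator
$$\mathcal L=L+\partial_y^2-\tfrac12y\partial_y$$
is self-adjoint on $\mathcal H=L^2(\Sigma\times\R,\,e^{-(|p|^2+y^2)/4})$ and has discrete spectrum. It has a basis of eigenfunctions that are products of an eigenfunction of $L$, with eigenvalue $\mu'$ say, and a Hermite polynomial of degree $j$; the corresponding eigenvalue is $\mu'-j/2$. Fix a number
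\begin{equation}\label{eq-Lambda}
\Lambda\ge m(2\mu_1+2)
\end{equation}
such that $-\lambda$, where $\lambda=\gamma\Lambda$, is not an eigenvalue of $\mathcal L$. Fix an integer $J\ge\Lambda$. Errors will be measured against the weight $\sigma^\Lambda$, where
$$\sigma=\frac{(r^2-t)^{1/2}}{q^{1/m}} .$$
Since $r^m=f$ and $-t\le q$,
\begin{equation}\label{eq-sigma}
(f/q)^{2/m}\le\sigma^2\le(f/q)^{2/m}+q^{2\gamma}\le2 .
\end{equation}

We introduce a small parameter $\eps>0$. The parameter $\rho$ is always taken sufficiently small depending on $\eps$, and in particular so that
\begin{equation}\label{eq-rho}
q^{\gamma/2}\le\eps^3\quad\text{on } S^1\times[t_0,0).
\end{equation}
Constants denoted by $C$, or implied by $O(\cdot)$, do not depend on $\eps$ or $\rho$. We write $v=O_*(h)$ if
$$q^{i/2+j}|\nabla^l\partial_z^i\partial_t^jv|\le C_{ijl}\,h\qquad\text{for all } i,j,l\ge0 .$$

We first describe the cross sections. There is a polynomial $U(s)=\sum_{k=1}^Js^kU_k$, with $U_k\in C^\infty(\Sigma)$ and $U_1=\phi$, such that
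$$E(s):=\mu sU'(s)-\mathcal M(U(s))$$
is $s^{J+1}$ times a smooth function of $(p,s)$. Indeed, the coefficient of $s^k$ in $E$ is $(k\mu-L)U_k$ plus an expression in $U_1,\dots,U_{k-1}$, and $k\mu-L$ is invertible for $k\ge2$ by condition (b). We substitute
$$s=\eps\,(f/q)^\mu=\eps\,r^{m\mu}q^{-\mu}.$$
This is a smooth function of $(z,t)$. By (\ref{eq-r}),
\begin{equation}\label{eq-s}
qs_t=\mu s,\qquad s=O_*(\eps\sigma^{m\mu}),\qquad \sqrt q\,s_z=O_*(q^\gamma),\qquad b=O_*(q^\gamma).
\end{equation}
Denote the error in (\ref{eq-u}) by $\mathcal E(u)=qu_t-\mathcal G(p,\jet u,b)$.

\begin{proposition}\label{prop-approx}
There is a smooth function $v=O_*(q^{\gamma/2})$ on $\Sigma\times S^1\times[t_0,0)$ such that $\bar u=U(s)+v$ satisfies
$$\mathcal E(\bar u)=O_*(\eps^3\sigma^\Lambda).$$
\end{proposition}

\begin{proof}
By (\ref{eq-s}) we have $E(s)=O_*(\eps^3\sigma^\Lambda)$. In view of (\ref{eq-rho}) it is enough to arrange that
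\begin{equation}\label{eq-goal}
\mathcal E(\bar u)-E(s)=O_*(q^{\gamma/2}\sigma^\Lambda).
\end{equation}
Introduce the variables
$$\tau=-\log(-t),\qquad \zeta=z(-t)^{-1/m},\qquad \alpha=(-t)^\gamma,\qquad\beta=(-t)^{1/2}.$$
Where $|\zeta|\le1$ we have $|z|\le\rho$, so $q=(-t)(1+\zeta^m)$ and
\begin{equation}\label{eq-inner}
\sigma^2=\frac{\zeta^2+\alpha^2}{(1+\zeta^m)^{2/m}},\qquad s=\frac{\eps\zeta^{m\mu}}{(1+\zeta^m)^\mu},
\end{equation}
$$b=\Big(\beta\sqrt{1+\zeta^m},\ \frac{m\alpha\zeta^{m-1}}{\sqrt{1+\zeta^m}},\ m(m-1)\alpha^2\zeta^{m-2}\Big).$$
On functions of $(p,\tau,\zeta,\alpha,\beta)$ the chain rule gives
$$\sqrt q\,\partial_z=\sqrt{1+\zeta^m}\,\alpha\partial_\zeta,\qquad q\partial_z^2=(1+\zeta^m)\alpha^2\partial_\zeta^2,\qquad q\partial_t=(1+\zeta^m)\mathcal D,$$
$$\mathcal D=\partial_\tau+\tfrac1m\zeta\partial_\zeta-\gamma\alpha\partial_\alpha-\tfrac12\beta\partial_\beta .$$
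We use these formulas to define $\mathcal E$ with $\tau,\zeta,\alpha,\beta$ regarded as independent variables.

Let $\mathcal P$ be the space of polynomials in $\tau$ with coefficients in $C^\infty(\Sigma)$. Let $\mathcal I_j$ be the space of homogeneous polynomials of degree $j$ in $(\zeta,\alpha,\beta)$, with coefficients in $\mathcal P$, that vanish for $\alpha=\beta=0$.

\begin{claim}\label{claim-onto}
The operator $\mathcal T=\mathcal D-L-\alpha^2\partial_\zeta^2$ maps $\mathcal I_j$ onto itself.
\end{claim}

\begin{proof}
On the coefficient of a given monomial, $\mathcal D-L$ acts as $\partial_\tau+c-L$ for some real $c$. This operator maps $\mathcal P$ onto $\mathcal P$. Indeed, on the kernel of $c-L$ it is $\partial_\tau$. On the orthogonal complement of the kernel $c-L$ is invertible, and the Neumann series terminates on every polynomial in $\tau$. The remaining term $\alpha^2\partial_\zeta^2$ preserves $\mathcal I_j$ and lowers the power of $\zeta$. So we can solve by downward induction on that power.
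\end{proof}

For $V\in\mathcal I_1+\dots+\mathcal I_J$ put $Z_V=\mathcal E(U(s)+V)-E(s)$. When $\alpha=\beta=0$, the quantities $b$, $\jet V$, $\mathcal DV$ and the entries of $\jet U(s)$ containing a $z$-derivative all vanish. Hence $Z_V=0$ there, by Lemma \ref{lem-equation}. Moreover $\jet(U(s)+V)$ and $b$ vanish at $(\zeta,\alpha,\beta)=0$. It follows that the part of degree $j$ of the Taylor series of $Z_V$ at that point lies in $\mathcal I_j$. By (\ref{eq-linearization}), adding $V_j\in\mathcal I_j$ to $V$ changes this series by $\mathcal TV_j$ plus terms of degree greater than $j$. Applying Claim \ref{claim-onto} for $j=1,\dots,J$, we obtain $V$ for which the series has no terms of degree at most $J$. We use a fixed linear right inverse of $\mathcal T$, so that $V$ is a polynomial in $\eps$ as well, and all bounds on $V$ are uniform in $\eps$.

For a sufficiently large $k_0$ and all large $\tau$, the function $Z_V$ is smooth on $\{|\zeta|\le1,\ |\alpha|+|\beta|\le\tau^{-k_0}\}$, and each of its derivatives is bounded there by a power of $\tau$. Integrate from $\alpha=\beta=0$ and apply Taylor's theorem to $\partial_\alpha Z_V$ and $\partial_\beta Z_V$. This gives
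$$|Z_V|\le C\tau^C(|\alpha|+|\beta|)(|\zeta|+|\alpha|+|\beta|)^J .$$
The operators $\nabla$, $\alpha\partial_\zeta$ and $\mathcal D$ preserve both vanishing properties of $Z_V$, so the same bound holds after applying any product of them.

Now return to the variables $(z,t)$. We have $\beta\le\alpha$ and $\tau^C\alpha\le Cq^{\gamma/2}$. By (\ref{eq-inner}),
$$V=O_*(q^{\gamma/2}),\qquad Z_V=O_*(q^{\gamma/2}\sigma^J)\qquad\text{for }|\zeta|\le1 .$$
Fix a smooth $\chi:\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$, and set $v=\chi(\zeta)V$. Then $v=O_*(q^{\gamma/2})$, and (\ref{eq-goal}) holds for $|\zeta|\le\frac12$. On the rest of the circle $f\ge2^{-m}(-t)$, so $\sigma$ is bounded below by (\ref{eq-sigma}). There (\ref{eq-goal}) follows from
$$\mathcal E(\bar u)-E(s)=qv_t-\big(\mathcal G(p,\jet\bar u,b)-\mathcal M(U(s))\big)=O_*(q^{\gamma/2}),$$
which holds by (\ref{eq-s}) and Lemma \ref{lem-equation}.
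\end{proof}

\section{Construction of the flow}\label{sec-exact}

\begin{proposition}\label{prop-exact}
For every sufficiently small $\eps$, and $\rho$ sufficiently small depending on $\eps$, equation (\ref{eq-u}) has a smooth solution $u=\bar u+w$ on $\Sigma\times S^1\times[t_0,0)$ with
$$|\jet w|\le C\eps^2\sigma^\Lambda .$$
\end{proposition}

\begin{proof}
By (\ref{eq-linearization}), the equation for $w$ is
\begin{equation}\label{eq-w}
qw_t=Lw+qw_{zz}+c\cdot\jet w-\mathcal E(\bar u),
\end{equation}
$$c=\int_0^1\big(\mathcal G_\xi(p,\jet\bar u+x\,\jet w,b)-\mathcal G_\xi(p,0,0)\big)\,dx .$$
Put $y=z/\sqrt{-t}$, so that $\zeta=\alpha y$. Let
$$W(p,y,\tau)=\chi(\zeta)\,w,\qquad \delta(\tau)=\eps^2e^{-\lambda\tau},\qquad\tau_0=-\log(-t_0).$$
Extending it by zero, we regard $W(\tau)$ as an element of $\mathcal H$, whose norm we denote by $\|\cdot\|$. By (\ref{eq-inner}),
\begin{equation}\label{eq-compare}
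C^{-1}\eps^2\sigma^\Lambda\le\delta(\tau)(1+y^2)^{\Lambda/2}\le C\eps^2\sigma^\Lambda\qquad\text{for }|\zeta|\le1 .
\end{equation}
Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto the span of the eigenfunctions of $\mathcal L$ with eigenvalue greater than $-\lambda$. Let $d>0$ be the distance from $-\lambda$ to the spectrum. The space $\Pi\mathcal H$ has finite dimension. Its elements are polynomials in $y$ of degree less than $2\mu_1+2\lambda$, and this number is less than $\Lambda$ by (\ref{eq-Lambda}).

The initial data will be parametrized by the ball
$$\mathcal B=\{a\in\Pi\mathcal H:\ \|a\|\le\delta(\tau_0)\}.$$
Let $\chi_0(y)$ be the value of $\chi(\zeta)$ at time $t_0$. As $\rho\to0$, the map $\tilde a\mapsto\Pi(\chi_0^2\tilde a)$ tends to the identity of $\Pi\mathcal H$. So for each $a\in\mathcal B$ there is a unique $\tilde a\in\Pi\mathcal H$ with $\Pi(\chi_0^2\tilde a)=a$, and $\|\tilde a\|\le2\|a\|$. Let $w$ be the maximal smooth solution of (\ref{eq-w}) with $w(t_0)=\chi_0\tilde a$. Then
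\begin{equation}\label{eq-initial}
\Pi W(\tau_0)=a,\qquad\|W(\tau_0)\|\le2\delta(\tau_0),\qquad q^{i/2}|\nabla^l\partial_z^iw(t_0)|\le C_0\eps^2\sigma^\Lambda
\end{equation}
for $i+l\le3$, where the last bound comes from (\ref{eq-compare}).

Let $K\ge2C_0+2$ be a constant, to be fixed in Step \ref{step-improve}. Until then $C$ is independent of $K$, and $\eps$ is small depending on $K$. We say that $w$ is \emph{controlled} on a time interval starting at $t_0$ if it exists on that interval and satisfies
\begin{equation}\label{eq-controlled}
|w|\le K\eps^2\sigma^\Lambda,\qquad\|\Pi W(\tau)\|\le\delta(\tau).
\end{equation}

\begin{step}\label{step-schauder}
As long as $w$ is controlled, $|\jet w|\le CK\eps^2\sigma^\Lambda$ and $|c|\le C\eps$. If $w$ is controlled on $[t_0,t_1)$ and $t_1<0$, then $w$ extends smoothly past $t_1$.
\end{step}

Given $(z,t)$, put $\hat q=q(z,t)$ and consider the cylinders
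$$\mathcal C_k=\Sigma\times\{(z',t'):\ |z'-z|\le k\hat q^{1/2},\ \max(t_0,t-k^2\hat q)\le t'\le t\},\qquad k=1,2 .$$
On $\mathcal C_2$ the function $q$ is comparable to $\hat q$, because $|\partial_z\sqrt q|=|b_2|/2$ is small. The function $(r^2-t)^{1/2}$ is uniformly Lipschitz in $z$ and is at least $\sqrt q$. So it, and hence $\sigma$, also varies by a bounded factor on $\mathcal C_2$. Let $[w]_{z,t}$ be the parabolic $C^{2,1/2}$ norm of $w$ on $\mathcal C_1$ in the variables $(p,z'/\hat q^{1/2},t'/\hat q)$.

Initially $[w]_{z,t}\le C\eps^2$. Suppose that $[w]_{z,t}\le\eps$ for all $z$ and all $t$ up to some time. Since $\bar u$ and $b$ are $O_*(\eps)$, the $C^{0,1/2}$ norm of $c$ in the rescaled variables is at most $C\eps$. Thus (\ref{eq-w}) is a uniformly parabolic linear equation on $\mathcal C_2$. The interior Schauder estimate, or the one up to the initial time (see \cite{lieberman}), together with Proposition \ref{prop-approx}, (\ref{eq-initial}) and (\ref{eq-controlled}), gives
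\begin{equation}\label{eq-schauder}
[w]_{z,t}\le CK\eps^2\sigma^\Lambda\le\eps/2 .
\end{equation}
By continuity in time, (\ref{eq-schauder}) holds as long as $w$ is controlled. The assertions of the step follow.

\begin{step}\label{step-L2}
As long as $w$ is controlled, $\|W\|\le3\delta$. If $\|\Pi W\|=\delta$ at such a time, then $\|\Pi W\|/\delta$ has a positive derivative at that time.
\end{step}

Since $(-t)\partial_t$ at fixed $z$ equals $\partial_\tau+\frac12y\partial_y$, equation (\ref{eq-w}) gives
$$W_\tau-\mathcal LW=\chi\,\frac{-\zeta^mLw+c\cdot\jet w-\mathcal E(\bar u)}{1+\zeta^m}+\Big(\frac{\zeta\chi'}m-\alpha^2\chi''\Big)w-2\alpha\chi'w_y .$$
We have $|\chi'|+|\chi''|\le C\zeta^m$ and $\zeta^m=\alpha^my^m\le\eps y^m$. So Step \ref{step-schauder} and (\ref{eq-compare}) yield
\begin{equation}\label{eq-source}
|W_\tau-\mathcal LW|\le CK\eps\,\delta(\tau)(1+y^2)^{(\Lambda+m)/2}.
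\end{equation}
In particular $\|W_\tau-\mathcal LW\|\le\frac d2\delta$ when $\eps$ is small. Let $\Pi^\perp=1-\Pi$. Wherever the norms are nonzero,
$$\frac{\partial}{\partial\tau}\frac{\|\Pi W\|}{\delta}\ge d\,\frac{\|\Pi W\|}{\delta}-\frac d2,\qquad
\frac{\partial}{\partial\tau}\frac{\|\Pi^\perp W\|}{\delta}\le-d\,\frac{\|\Pi^\perp W\|}{\delta}+\frac d2 .$$
The second inequality and (\ref{eq-initial}) give $\|\Pi^\perp W\|\le2\delta$, and hence $\|W\|\le3\delta$. The first inequality gives the statement about the derivative.

\begin{step}\label{step-improve}
The constant $K$ can be chosen, independently of $\eps$ and $\rho$, so that $|w|\le\frac12K\eps^2\sigma^\Lambda$ as long as $w$ is controlled.
\end{step}

We use the barrier $B=\phi_1(p)\sigma^\Lambda$ in the region $|z|\ge R\sqrt{-t}$. Put $\eta^2=q/(r^2-t)\le1$. From $\log\sigma=\frac12\log(r^2-t)-\frac1m\log q$ we get
$$q\,\partial_t\log\sigma=\frac1m-\frac{\eta^2}2,\qquad q|\partial_z\log\sigma|^2+q|\partial_z^2\log\sigma|\le C(\eta^2+q^{2\gamma}).$$
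Assume that $\rho$ is so small that $(R+1)\alpha\le\frac12$ for $t\ge t_0$. Then $r\ge R\sqrt{-t}$ in our region, and so $\eta^2\le r^{m-2}+R^{-2}\le q^{2\gamma}+R^{-2}$. Therefore
$$qB_t-LB-qB_{zz}-c\cdot\jet B\ge\Big(\frac\Lambda m-\mu_1-CR^{-2}-C\eps\Big)B .$$
By (\ref{eq-Lambda}) we can fix $R$, independently of $K$, so that the right hand side is at least $B\ge\sigma^\Lambda$ for all small $\eps$.

For $|y|\le R+1$ we have $W=w$. Apply the local $L^2$--$L^\infty$ estimate for $\partial_\tau-\mathcal L$ on $\Sigma\times\{|y|\le R+1\}\times[\max(\tau_0,\tau-1),\tau]$. We use $\|W\|\le3\delta$, the initial bound (\ref{eq-initial}), and (\ref{eq-source}) with $K\eps\le1$. The result is
$$|w|\le C_1\eps^2\sigma^\Lambda\qquad\text{for }|z|\le R\sqrt{-t},$$
where $C_1\ge\max(1,C_0)$ does not depend on $K$. In particular $|w|\le C_1\eps^2B$ on the parabolic boundary of the region $|z|\ge R\sqrt{-t}$. Since $|\mathcal E(\bar u)|\le\eps^2\sigma^\Lambda$ for small $\eps$, the maximum principle for (\ref{eq-w}) gives $|w|\le C_1\eps^2B$ in that region. We take $K=4C_1\max\phi_1$.

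\begin{step}
For some $a\in\mathcal B$ the solution is controlled on $[t_0,0)$.
\end{step}

Suppose not, and let $\tau(a)<\infty$ be the supremum of the values of $\tau$ up to which the solution is controlled. By Steps \ref{step-schauder} and \ref{step-improve}, the solution exists slightly beyond $\tau(a)$, and the first inequality in (\ref{eq-controlled}) is strict there. By Step \ref{step-L2}, $\tau(a)$ is then the first time at which $\|\Pi W\|/\delta=1$, and this ratio crosses the value $1$ with a positive derivative. Solutions depend continuously on their initial data, so $\tau(a)$ is continuous in $a$. Also $\tau(a)=\tau_0$ for $a\in\partial\mathcal B$. Hence
$$a\mapsto\frac{\delta(\tau_0)}{\delta(\tau(a))}\,\Pi W(\tau(a))$$
is a continuous retraction of $\mathcal B$ onto $\partial\mathcal B$, which is impossible.

By Step \ref{step-schauder}, a solution that is controlled on $[t_0,0)$ satisfies the required estimate.
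\end{proof}

\section{Singularity models that are not self-similar}\label{sec-models}

Let $M_t$, $t_0\le t<0$, be the mean curvature flow given by (\ref{eq-tube}) and Proposition \ref{prop-exact}. Since $|\jet u|+|b|\le C\eps$, Lemma \ref{lem-equation} shows that $M_t$ is embedded if $\Sigma$ is, and that
\begin{equation}\label{eq-curv}
\sqrt q\,H=H_\Sigma(p)+O(\eps),\qquad q|A|^2=|A_\Sigma|^2(p)+O(\eps).
\end{equation}
We have $q\ge-t$, with equality at $z=0$. Hence
\begin{equation}\label{eq-max}
(-t)\max_{M_t}|A|^2=\max_\Sigma|A_\Sigma|^2+O(\eps).
\end{equation}
So the flow becomes singular at time $0$ and is of type I. The curvature stays bounded where $z$ is bounded away from $0$, and $X\to0$ as $(z,t)\to(0,0)$. Thus the origin is the only singular point. We now rescale around cross sections that approach it slowly.

\begin{lemma}\label{lem-limit}
If $\eps$ is small, there is a mean curvature flow $N_t=\sqrt{1-t}\,\Sigma_{u_\infty(t)}$, $t<0$, in $\R^n$ such that
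\begin{equation}\label{eq-expansion}
u_\infty(t)=\eps(1-t)^{-\mu}\phi+O\big((1-t)^{-2\mu}\big)\quad\text{in }C^2(\Sigma)
\end{equation}
and the following holds. If $z_i\to0$, $z_i\neq0$, and $\ell_i=|z_i|^{m/2}$, then the flows
$$\ell_i^{-1}\big(M_{\ell_i^2t}-\Psi(0,z_i)\big),\qquad t<0,$$
converge to $N_t\times\R$ smoothly on compact sets. If $\Sigma$ is embedded, so is $N_t$.
\end{lemma}

\begin{proof}
Put $u_i(p,y,t)=u(p,z_i+\ell_iy,\ell_i^2t)$. Since $\ell_i/|z_i|\to0$, at the points $(z_i+\ell_iy,\ell_i^2t)$ we have
$$\ell_i^{-2}q\to1-t,\qquad s\to\eps(1-t)^{-\mu},\qquad\sigma^m\to(1-t)^{-1},\qquad b\to0,\qquad v\to0,$$
smoothly on compact sets. By (\ref{eq-schauder}) and higher Schauder estimates, a subsequence of the $u_i$ converges smoothly to a function $u_\infty$ on $\Sigma\times\R\times(-\infty,0)$. With $\jet$ formed from $q=1-t$ and $\partial_y$, it satisfies
\begin{equation}\label{eq-limit}
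\begin{gathered}
(1-t)\partial_tu_\infty=\mathcal G(p,\jet u_\infty,0),\\
\big|\jet\big(u_\infty-U(\eps(1-t)^{-\mu})\big)\big|\le C\eps^2(1-t)^{-\Lambda/m}.
\end{gathered}
\end{equation}

These conditions determine $u_\infty$. Indeed, the difference $D$ of two such functions solves
$$(1-t)D_t=LD+(1-t)D_{yy}+c\cdot\jet D,\qquad|c|\le C\eps .$$
For small $\eps$ the function $\phi_1(1-t)^{-\mu_1-1}$ is a supersolution of this equation. The maximum principle for bounded solutions gives, for $t'<t<0$,
$$(1-t)^{\mu_1+1}\sup|D(t)|\le C(1-t')^{\mu_1+1}\sup|D(t')|\le C(1-t')^{\mu_1+1-\Lambda/m}.$$
Letting $t'\to-\infty$ and using (\ref{eq-Lambda}) we obtain $D=0$.

Consequently the whole sequence converges, and the limit does not depend on the $z_i$. Since (\ref{eq-limit}) is invariant under translations in $y$, the function $u_\infty$ is independent of $y$. So $(1-t)\partial_tu_\infty=\mathcal M(u_\infty)$, and $N_t$ moves by mean curvature. It is a small graph over $\sqrt{1-t}\,\Sigma$, and (\ref{eq-expansion}) follows from (\ref{eq-limit}) because $\Lambda/m\ge2\mu$. Finally,
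$$\ell_i^{-1}\big(\Psi(\ell_ix,z_i+\ell_iy)-\Psi(0,z_i)\big)\to(x,y),$$
which gives the convergence of the flows.
\end{proof}

\begin{lemma}\label{lem-notsimilar}
No two time slices of $N_t\times\R$ are similar.
\end{lemma}

\begin{proof}
Since $N_t$ is compact, a similarity between two slices preserves the direction of the factor $\R$. So it suffices to consider $N_t$. Suppose that a similarity with ratio $k$ takes $N_{t_1}$ to $N_{t_2}$, where $t_1<t_2$. The area is strictly decreasing, so $k<1$, and the similarity has a fixed point $x_0$. Define $T'>t_2$ by $T'-t_2=k^2(T'-t_1)$. Then
$$(T'-t)^{-(n-1)/2}\int_{N_t}e^{-|x-x_0|^2/4(T'-t)}$$
takes the same value at $t_1$ and $t_2$. By the monotonicity formula \cite{huisken},
\begin{equation}\label{eq-shrinker}
H=\frac{\langle x-x_0,\nu\rangle}{2(T'-t)}\quad\text{on }N_t
\end{equation}
for $t_1\le t\le t_2$. So $N_{t_2}$ is also a time slice of an ancient flow that shrinks homothetically to $(x_0,T')$. Two smooth flows of closed immersed hypersurfaces that agree at one time agree at all earlier times \cite{huang}. Hence (\ref{eq-shrinker}) holds for all $t\le t_2$.

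With $u=u_\infty$ and $q=1-t$, equation (\ref{eq-shrinker}) reads
$$\langle\nu,\nu_u\rangle\,\mathcal M(u)=\frac{T'-1}{2(T'-t)}\langle P,\nu_u\rangle+\frac{\sqrt q}{2(T'-t)}\langle x_0,\nu_u\rangle .$$
Let $t\to-\infty$. By (\ref{eq-expansion}) the left hand side is $q^{-\mu}(\eps\mu\phi+o(1))$. If $x_0\ne0$, the right hand side is $q^{-1/2}(\frac12\langle x_0,\nu\rangle+o(1))$. If $x_0=0$ and $T'\neq1$, it is $q^{-1}((T'-1)H_\Sigma+o(1))$. In both cases the leading coefficient is not identically zero, because $\Sigma$ is closed, and we contradict condition (c). If $x_0=0$ and $T'=1$, the right hand side vanishes, and we contradict $\phi\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-embedded}]
Take $\Sigma$ and $\phi$ from Lemma \ref{lem-eigen}(i). Then $M_t$ is a closed embedded flow of type I with one singular point. Let $p_*$ be a maximum point of $|A_\Sigma|$, let $t_*<0$, and let $z_i$ and $\ell_i$ be as in Lemma \ref{lem-limit}. Put $t_i=\ell_i^2t_*$ and $x_i=X(p_*,z_i,t_i)$. By (\ref{eq-curv}),
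$$(-t_i)\,Q_i^2=\frac{-t_*}{1-t_*}\Big(\max_\Sigma|A_\Sigma|^2+O(\eps)\Big).$$
Comparing with (\ref{eq-max}), we see that (\ref{eq-theta}) holds if $\eps$ is small and $-t_*$ is large, depending on $\theta$. By Lemma \ref{lem-limit}, $\ell_iQ_i$ has a positive limit, and the singularity model is $N_t\times\R$ up to a parabolic dilation and a translation in space and time. Lemma \ref{lem-notsimilar} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-immersed}]
Take $\Sigma$ and $\phi=\cos(\vartheta/2)$ from Lemma \ref{lem-eigen}(ii), and $m=16$. Then $M_t$ is a type I flow of immersed tori, and $H>0$ by (\ref{eq-curv}). We have to locate the maximum of $|A|$. Put $h=f/q\in[0,1)$, so that $s=\eps h^{7/8}$ and $-t=(1-h)q$. The curvature of the curve $\Sigma_{U(s)}$ is
$$\frac1{\sqrt2}-s\Big(\frac12\partial_\vartheta^2+\frac12\Big)\phi+O(s^2)=\frac1{\sqrt2}-\frac38\,s\cos\frac\vartheta2+O(s^2).$$
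By Lemma \ref{lem-equation}, (\ref{eq-s}) and Propositions \ref{prop-approx} and \ref{prop-exact}, the quantity $\sqrt q\,|A|$ differs from this by $O(q^{\gamma/2}+\eps^2\sigma^\Lambda)$. By (\ref{eq-sigma}) and (\ref{eq-Lambda}), this error is $O(q^{\gamma/2}+s^2)$. We also have $\sqrt{1-h}\,q^{\gamma/2}\le(-t)^{\gamma/2}$. So for small $\eps$,
$$\Gamma_-(h)-C(-t)^{\gamma/2}\le\sqrt{-t}\,\max_{p\in\Sigma}|A|(p,z,t)\le\Gamma_+(h)+C(-t)^{\gamma/2},$$
where
$$\Gamma_-(h)=\sqrt{1-h}\Big(\frac1{\sqrt2}+\frac\eps4h^{7/8}\Big),\qquad\Gamma_+(h)=\sqrt{1-h}\Big(\frac1{\sqrt2}+\eps h^{7/8}\Big).$$
Because $7/8<1$, there is $h_1\in(0,1)$ with $\Gamma_-(h_1)>1/\sqrt2$. For every $t$ close to $0$ the value $h_1$ is attained at some $z$. On the other hand, $\Gamma_+(0)=1/\sqrt2$ and $\Gamma_+(1)=0$. Hence for $t$ close to $0$ the maximum of $|A|$ on $M_t$ is attained only where $h$ lies in a fixed compact subset of $(0,1)$.

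Let $t_i\to0$, and let $X(p_i,z_i,t_i)$ be maximum points of $|A|$ on $M_{t_i}$. We have shown that $f(z_i)$ is comparable to $-t_i$. So $z_i\to0$, $z_i\ne0$ for large $i$, and $t_i/\ell_i^2$ stays in a compact subset of $(-\infty,0)$. By Lemma \ref{lem-limit}, every singularity model along this sequence is $N_t\times\R$ up to a parabolic dilation and a translation. We conclude by Lemma \ref{lem-notsimilar}.
\end{proof}

\section{More on singularity models of embedded surfaces}\label{sec-surfaces}

In the examples above, the unstable shrinker $\Sigma\times\R$ is seen near infinitely many points, at scales much smaller than their distance from the singular point. An embedded surface does not have enough genus for this to happen. A related idea underlies the results of \cite{bamler-kleiner} on nongeneric singular points. We will use the following theorems.
\begin{itemize}
\item Every blow-up limit of a mean curvature flow of closed embedded surfaces in $\R^3$, with fixed or moving centers, has multiplicity one (Bamler and Kleiner \cite{bamler-kleiner}).
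\item A connected, properly embedded shrinker in $\R^3$ on which any two loops have even intersection number is a plane, a round sphere or a round cylinder (Brendle \cite{brendle}).
\item An ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ whose entropy is at most that of the round cylinder is a static plane, a shrinking sphere, a shrinking cylinder, a translating bowl or an ancient oval (K.~Choi, Haslhofer and Hershkovits \cite{low-entropy}). Blow-up limits of closed embedded flows extend to Brakke flows in this class.
\item A closed convex ancient solution with $|A|^2\le C/(-t)$ is a shrinking sphere (Huisken and Sinestrari \cite{hs}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm-surfaces}]
We may assume that $x_i\to x_0$. Put $r_i=\sqrt{T-t_i}$. After passing to a subsequence, one of two cases occurs.

\begin{case}
The ratio $|x_i-x_0|/r_i$ is bounded.
\end{case}

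Then the model shrinks homothetically by Theorem \ref{thm-huisken}.

\begin{case}
$|x_i-x_0|/r_i\to\infty$.
\end{case}

By (\ref{eq-typeI}) and the area bounds given by the monotonicity formula, a subsequence of the flows $r_i^{-1}(M_{T+r_i^2t}-x_i)$ converges smoothly to a proper flow $S_t$, $t<0$, with $|A|^2\le C/(-t)$. Two sheets of the limit cannot cross. If they touched, they would coincide locally at earlier times by the strong maximum principle, contrary to multiplicity one. So $S_t$ is embedded and the convergence is single sheeted. Up to a dilation and a time shift, the singularity model is a component of $S_t$.

Let $\sqrt{-t}\,S$ be a blow-down of $S_t$; it is a shrinking flow by the monotonicity formula. By a diagonal argument it is also a blow-up limit of $M_t$. So $S$ is smooth and properly embedded, and the convergence to it is smooth and single sheeted.

\begin{claim}
Any two loops on $S$ have even intersection number.
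\end{claim}

\begin{proof}
Otherwise some $S_{t'}$ contains two loops with odd intersection number. For large $i$ so does $M_{T+r_i^2t'}$, within distance $Cr_i$ of $x_i$. Let these loops move with the parametrization (\ref{eq-mcf}). Their speed is at most $C(T-t)^{-1/2}$, so up to time $T$ they stay in the ball of radius $C'r_i$ around $x_i$, with $C'$ independent of $i$. Since $x_i\to x_0$ and $r_i=o(|x_i-x_0|)$, for every $k$ we can find $k$ of these balls that are pairwise disjoint. At a time close to $T$ we then have $k$ mutually disjoint pairs of loops on $M$, each pair with odd intersection number. Hence $\dim H_1(M;\mathbb Z_2)\ge2k$ for every $k$, which is impossible.
\end{proof}

By Brendle's theorem, each component of $S$ is a plane through the origin, the sphere of radius $2$ centered at the origin, or a cylinder of radius $\sqrt2$ whose axis passes through the origin. Any two of these surfaces meet, so $S$ is connected. By the monotonicity formula the entropy of $S_t$ is at most the Gaussian area of $S$, and hence at most the entropy of the cylinder. So $S_t$ is one of the five flows listed above. It is not a plane, since the model is not flat. The bound $|A|^2\le C/(-t)$ excludes the bowl and, by the theorem of Huisken and Sinestrari, the oval. Therefore $S_t$ is a shrinking sphere or cylinder.
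\end{proof}

\end{document}
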